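\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\mfd}{\mathfrak{d}}
\newcommand{\mfh}{\mathfrak{h}}
\newcommand{\mfl}{\mathfrak{l}}
\newcommand{\mfn}{\mathfrak{n}}
\newcommand{\mfs}{\mathfrak{s}}
\newcommand{\mfu}{\mathfrak{u}}
\newcommand{\Sha}{\mathrm{III}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\M}{M}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Tr}{Tr}
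\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\cores}{cor}
\DeclareMathOperator{\chara}{char}

\begin{document}

\title[Lifting Galois representations for large $p$]{Lifting Galois representations of global fields modulo $p^{2}$ for large $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a global field and $k$ a finite field of characteristic
$p\neq\chara F$. Suppose that $n\geq27$ and that $p$ is large compared
with $n$. We prove that all $n$-dimensional representations of the
absolute Galois group of $F$ over $k$ lift to the Witt ring $W_{2}(k)$
if and only if $F(\mu_{p})$ contains $\mu_{p^{2}}$. The ``if'' part holds
for every $n$, and the ``only if'' part for every $p\geq11$. In
particular, for each $p\geq11$ there is a $27$-dimensional mod $p$
representation of $\Gal(\overline{\Q}/\Q)$ with no lift modulo $p^{2}$.
\end{abstract}

\maketitle

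\section{Introduction}

Let $F$ be a field with absolute Galois group $\Gamma_{F}$, and let $k$
be a finite field of characteristic $p\neq\chara F$. Write $W_{2}(k)$ for
the Witt vectors of length two, so that $W_{2}(\F_{p})=\Z/p^{2}$. We say
that a continuous representation $\Gamma_{F}\rightarrow\GL_{n}(k)$
\emph{lifts} if it is the reduction of a continuous representation
$\Gamma_{F}\rightarrow\GL_{n}(W_{2}(k))$.

Khare and Serre \cite{Khare} showed that every representation of
dimension two lifts, which led to the question whether this holds in all
dimensions \cite[Question~1.1]{KL}. B\"ockle \cite{Boeckle} answered it
positively for local fields, and for global fields under a largeness
hypothesis on the image. Khare and Larsen \cite[Theorem~B]{KL} answered
it positively for $n=3$, $k=\F_{p}$, $p$ odd, and global fields
containing $\mu_{p^{2}}$. Florence conjectured that over any field
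containing $\mu_{p^{2}}$, triangular representations have triangular
lifts (see \cite[Conjecture~1.2]{MS1}), and this was proved for local
fields in \cite{CDF}. For general fields, Merkurjev and Scavia
\cite{MS1,MS2} answered the question negatively and disproved the
conjecture, for all $n\geq3$ and all odd $p$. Very recently, Scavia
\cite{Scavia} proved that over a global field every mod $2$
representation lifts, and that for each odd $p$ there are mod $p$
representations of global fields which do not.

We consider global fields when $n$ is fixed and $p$ is large, which is
the range of general lifting theorems such as those in \cite{FKP}. We
prove that if $n\geq27$ and $p$ exceeds a bound depending only on $n$,
then for every global field $F$,
\[
\text{every }\Gamma_{F}\rightarrow\GL_{n}(k)\text{ lifts}
\quad\Longleftrightarrow\quad
\mu_{p^{2}}\subset F(\mu_{p}).
\]
The precise statement is Theorem~\ref{thm:Main}. The implication from
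right to left holds for all $n$, and also for triangular representations.
For large $p$ it thus extends the theorem of Khare and Larsen to all
dimensions, and it proves Florence's conjecture for global fields. The
converse shows that no bound on $p$ in terms of $n$ ensures liftability
over $\Q$, or over any other fixed number field. The existence of
non-liftable representations of global fields is due to Scavia, and we
have not been able to compare our examples with his in detail. The
purpose of ours is to make the criterion exact, in a dimension which
depends neither on $p$ nor on $F$.

The positive half rests on an idea of Stasinski \cite{Stasinski}. He
showed that a matrix in Weyr normal form has a lift whose centraliser in
$\SL_{n}(W_{2}(k))$ maps onto its centraliser in $\SL_{n}(k)$, and used
this to extend characters of the congruence kernel to their stabilisers.
By local duality, such characters detect the obstruction to lifting a
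representation of a local Galois group. To treat the remaining global
obstruction, we associate a nilpotent Lie algebra to each class in the
dual Tate--Shafarevich group, and apply Stasinski's idea to this Lie
algebra (see Section~\ref{sec:Unipotent}). No normal form is available
there, and the surjectivity on centralisers comes instead from comparing
$W_{2}(k)$ with rings of dual numbers (Theorem~\ref{thm:centralisers}).

The negative half rests on a nilpotent operator $x$ with an invariant
subspace which is preserved by no operator $D$ satisfying $[D,x]=x$
(Lemma~\ref{lem:linear}). Frobenius acts through such a $D$ in a lift at
a tamely ramified place whose norm is not $1$ modulo $p^{2}$. We
construct a representation for which any lift would give a Brauer class
with exactly one non-zero local invariant.

Our bound on $p$ in the positive half is not explicit, and we do not
determine the least number that can replace $27$. In
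Section~\ref{sec:Semisimple} we observe that non-liftable representations
of global fields are never semisimple.

\section{\label{sec:Notation}Notation and preliminaries}

Throughout, $p$ is an odd prime, $k$ is a finite field of characteristic
$p$, and $R=W_{2}(k)$. Multiplication by $p$ identifies $k$ with $pR$.
Local and global fields have characteristic different from $p$, and
homomorphisms and cocycles on profinite groups are continuous. For a
place $v$ of a global field $K$, we write $\Gamma_{v}\subset\Gamma_{K}$
for a decomposition group, and
\[
\Sha^{i}(K,A)=\ker\Big(H^{i}(K,A)\longrightarrow\prod_{v}H^{i}(K_{v},A)\Big).
\]
For a finite $k[\Gamma_{K}]$-module $A$, put $A(1)=A\otimes\mu_{p}$ and
$A^{*}=\Hom_{k}(A,k)$. If $\mu_{p}\subset K$, a non-trivial character
$k\rightarrow\mu_{p}$ identifies $A^{*}$ with $\Hom(A,\mu_{p})$. We use
the following facts \cite[7.2.6, 8.6.7, 8.1.17]{NSW}.
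\begin{enumerate}
\item[(F1)] If $K\supset\mu_{p}$ is a non-archimedean local field, a
class $o\in H^{2}(K,A)$ is zero provided that $f_{*}o=0$ in $H^{2}(K,k)$
for every $\Gamma_{K}$-invariant $f\in A^{*}$.
\item[(F2)] If $K\supset\mu_{p}$ is a global field, there is a perfect
pairing $\langle\,,\rangle$ between $\Sha^{2}(K,A)$ and
$\Sha^{1}(K,A^{*})$. It satisfies
$\langle g_{*}o,c\rangle=\langle o,g^{*}c\rangle$ for module
homomorphisms $g$.
\item[(F3)] If $K$ is a global field, then $\Sha^{2}(K,\mu_{p})=0$, and
the local invariants of any class in $H^{2}(K,\mu_{p})$ sum to zero.
\end{enumerate}

If $G$ is a smooth affine group scheme over $\Z$, a homomorphism
$\Gamma_{K}\rightarrow G(k)$ lifts to $G(R)$ exactly when its obstruction
class in $H^{2}(K,\Lie(G)\otimes k)$ vanishes. Hence liftability can be
checked over any finite separable extension of $K$ of degree prime to
$p$. For $G=\GL_{n}$ it also follows that liftability is unaffected by
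enlarging $k$, and that a direct sum lifts if and only if each summand
does.

Let $\mfl$ be a finite nilpotent Lie ring of $p$-power order and class
less than $p$. We write $\exp\mfl$ for the set $\mfl$ with the
Baker--Campbell--Hausdorff product. By the Lazard correspondence
\cite[Chapter~10]{Khukhro}, the subgroups of $\exp\mfl$ are the Lie
subrings of $\mfl$, and conjugation by $x$ is the map $\exp(\ad x)$. Let
$\mfn_{n}$ be the Lie ring of strictly upper triangular $n\times n$
integer matrices. For $p>n$, the matrix exponential identifies
$\exp(\mfn_{n}\otimes k)$ and $\exp(\mfn_{n}\otimes R)$ with the
unitriangular groups over $k$ and $R$.

Finally, let $\hat{\mfl}$ be a Lie algebra which is free of finite rank
over $R$ and nilpotent of class less than $p$, and put
$\mfl=\hat{\mfl}/p\hat{\mfl}$. The kernel of
$\exp\hat{\mfl}\rightarrow\exp\mfl$ is $p\hat{\mfl}\cong\mfl$. A
homomorphism $\rho:\Gamma_{K}\rightarrow\exp\mfl$ therefore has an
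obstruction class
\[
o(\rho,\hat{\mfl})\in H^{2}(K,\mfl),
\]
where $\gamma$ acts on $\mfl$ by $\exp(\ad\rho(\gamma))$. This class is
functorial in $\hat{\mfl}$.

\section{\label{sec:Centralisers}Lifting of centralisers}

For a linear form $f$ on a Lie algebra $\mfl$, the centraliser of $f$ is
the subalgebra $C(f)=\{x\in\mfl\mid f([x,\mfl])=0\}$.

\begin{defn}
Let $\hat{\mfl}$ be a Lie algebra which is free of finite rank over a
local ring, and let $\mfl$ be its reduction to the residue field. We say
that $\hat{\mfl}$ has \emph{liftable centralisers} if every linear form
$f$ on $\mfl$ lifts to a linear form $\hat{f}$ on $\hat{\mfl}$ such that
$C(\hat{f})\rightarrow C(f)$ is surjective.
\end{defn}

The next result takes the place of the surjectivity theorem for Weyr
matrices in \cite{Stasinski}.

\begin{thm}
\label{thm:centralisers}Let $\mfu$ be a Lie ring, free of finite rank
over $\Z$, and let $d\geq1$. If $p$ exceeds a bound depending only on
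$\mfu$ and $d$, then the following hold.
\begin{enumerate}
\item The Lie algebra $\mfu\otimes R$ has liftable centralisers.
\item Let $\mfl$ be a nilpotent Lie algebra of dimension at most $d$ over
$k$, and $\pi:\mfl\rightarrow\mfu\otimes k$ a homomorphism. Then $\pi$ is
the reduction of a homomorphism
$\hat{\pi}:\hat{\mfl}\rightarrow\mfu\otimes R$, where $\hat{\mfl}$ is free
over $R$, nilpotent of class at most $d$, and has liftable centralisers.
\end{enumerate}
\end{thm}

\begin{proof}
Both assertions make sense for any local ring and its residue field.
Written in terms of structure constants and coordinates, they quantify
over boundedly many ring elements. The conditions on these elements say
that certain integer polynomials vanish or take non-invertible values.
The two assertions therefore form a single first-order sentence $\Phi$ in
the language of rings. For any field $\kappa$, the ring
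$\kappa[t]/t^{2}$ satisfies $\Phi$, because Lie algebras, homomorphisms,
linear forms and centralisers all lift by extension of scalars.

Suppose that $\Phi$ fails for rings $W_{2}(k_{i})$ with
$\chara k_{i}\rightarrow\infty$. By \L o\'s's theorem it fails for a
non-principal ultraproduct of these rings. This ultraproduct is a local
ring whose maximal ideal is non-zero, principal and of square zero, and
whose residue field $\kappa$ has characteristic zero. By Cohen's
structure theorem it is isomorphic to $\kappa[t]/t^{2}$, a contradiction.
\end{proof}

This is a simple instance of the transfer principle of Ax--Kochen and
Ershov. Hadas \cite{Hadas} used a related comparison to study character
degrees of groups over finite local rings.

As in \cite{Stasinski}, surjectivity on centralisers lets us extend a
character of the congruence kernel to its stabiliser. This has the
following consequence.

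\begin{lem}
\label{lem:local}Let $\hat{\mfl}$ be a nilpotent Lie algebra over $R$ of
class less than $p$ with liftable centralisers. Let $K$ be a
non-archimedean local field containing $\mu_{p^{2}}$. Then
$o(\rho,\hat{\mfl})=0$ for every $\rho:\Gamma_{K}\rightarrow\exp\mfl$.
\end{lem}

\begin{proof}
Let $f\in\mfl^{*}$ be $\Gamma_{K}$-invariant. Since $\ad x$ is a
polynomial without constant term in $\exp(\ad x)-1$, we have
$\rho(\Gamma_{K})\subset C(f)$. Choose a lift $\hat{f}$ such that
$C(\hat{f})$ maps onto $C(f)$. The preimage of $C(f)$ in $\hat{\mfl}$ is
then
\[
\mfs=C(\hat{f})+p\hat{\mfl}.
\]
As $p^{2}=0$ in $R$, the form $\hat{f}$ vanishes on $[\mfs,\mfs]$. Hence
it is a group homomorphism $\exp\mfs\rightarrow R$, and it restricts to
$f$ on $p\hat{\mfl}\cong\mfl$. It thus gives a morphism from the extension
$\exp\mfs\rightarrow\exp C(f)$ to the extension $R\rightarrow k$.
Consequently $f_{*}o(\rho,\hat{\mfl})$ is the obstruction to lifting the
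additive character $f\circ\rho:\Gamma_{K}\rightarrow k$ to $R$.

The additive group of $R$ is free over $\Z/p^{2}$, and
$H^{1}(K,\Z/p^{2})\rightarrow H^{1}(K,\Z/p)$ is surjective by Kummer
theory. So this obstruction vanishes, and (F1) gives the result.
\end{proof}

\section{\label{sec:Unipotent}Unipotent representations}

In this section $\mfu$ is a nilpotent Lie ring, free of rank $d-1$ over
$\Z$, and $\mfu_{k}=\mfu\otimes k$. We assume that $p>d$. Our aim is the
following global version of Lemma~\ref{lem:local}.

\begin{thm}
\label{thm:unipotent}Suppose that $p$ exceeds the bound of
Theorem~\ref{thm:centralisers} for $\mfu$ and $d$. If $K$ is a global
field containing $\mu_{p^{2}}$, then every
$\rho:\Gamma_{K}\rightarrow\exp\mfu_{k}$ lifts to $\exp(\mfu\otimes R)$.
\end{thm}

Fix such $K$ and $\rho$. We first show that a locally split extension of
the Galois module $\mfu_{k}$ gives rise to a Lie algebra through which
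$\rho$ factors.

\begin{lem}
\label{lem:bracket}Let
$0\rightarrow k\rightarrow M\xrightarrow{\pi}\mfu_{k}\rightarrow0$ be an
extension of $k[\Gamma_{K}]$-modules which splits over every
$\Gamma_{v}$. There exist a submodule $\mfl\subset M$, a nilpotent
$k$-Lie algebra structure on $\mfl$, and a homomorphism
$\rho':\Gamma_{K}\rightarrow\exp\mfl$, such that:
\begin{enumerate}
\item $\pi|_{\mfl}$ is a homomorphism of Lie algebras and
$\pi\circ\rho'=\rho$;
\item each $\gamma\in\Gamma_{K}$ acts on $\mfl\subset M$ by
$\exp(\ad\rho'(\gamma))$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $\gamma_{M}$ for the action of $\gamma$ on $M$. These operators
form a $p$-group, so they are unitriangular in some basis. Then
$\gamma\mapsto(\log\gamma_{M},\rho(\gamma))$ is a homomorphism into
$\exp((\mfn_{d}\otimes k)\oplus\mfu_{k})$. Its image $\mfd_{0}$ is a
subgroup, hence a Lie subring. Let $\mfd$ be the $k$-span of $\mfd_{0}$.
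Every $(X,x)\in\mfd$ satisfies
\[
X(k)=0,\qquad\pi X=(\ad x)\pi.
\]
For $x\in\mfu_{k}$, let $\tilde{x}$ denote any preimage of $x$ in $M$.

Suppose that $(X,x)\in\mfd_{0}$ is the image of $\gamma$. By
Chebotarev's theorem, $\gamma$ acts on $M$ as an element of some
decomposition group, so $\pi$ has a $\gamma$-equivariant linear section.
Since $\gamma$ fixes $x=\rho(\gamma)$, it fixes one preimage of $x$, and
therefore all of them. Thus $X\tilde{x}=0$. Applying this to a sum of two
elements of $\mfd_{0}$, and extending $k$-bilinearly, we obtain
\begin{equation}
X\tilde{y}=-Y\tilde{x}\qquad\text{for all }(X,x),(Y,y)\in\mfd.
\label{eq:skew}
\end{equation}

Let $\mfh\subset\mfu_{k}$ be the second projection of $\mfd$. It is a
subalgebra containing $\rho(\Gamma_{K})$, hence also a submodule. Put
$\mfl=\pi^{-1}(\mfh)$ and define
\[
[\tilde{x},\tilde{y}]=X\tilde{y},\qquad\text{where }(X,x)\in\mfd.
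\]
By (\ref{eq:skew}), this is independent of the choice of $X$, and it is
bilinear and alternating. We have $\pi[\tilde{x},\tilde{y}]=[x,y]$ and
$([X,Y],[x,y])\in\mfd$, so
\[
[[\tilde{x},\tilde{y}],\tilde{z}]=[X,Y]\tilde{z}
=[\tilde{x},[\tilde{y},\tilde{z}]]-[\tilde{y},[\tilde{x},\tilde{z}]].
\]
Hence $\mfl$ is a Lie algebra. It is a central extension of $\mfh$ by
$k$, so it is nilpotent. If $\tilde{x}$ lies over $\rho(\gamma)$, then
$\ad\tilde{x}$ is the restriction of $\log\gamma_{M}$ to $\mfl$. Thus any
lift $\rho'$ of $\rho$ to $\exp\mfl$ satisfies both conditions.

The obstruction to the existence of $\rho'$ lies in $H^{2}(K,k)$, and by
(F3) it suffices to show that it vanishes locally. Let
$j:\mfu_{k}\rightarrow M$ be a $\Gamma_{v}$-equivariant linear section.
For $x=\rho(\gamma)$ with $\gamma\in\Gamma_{v}$, and
$y\in\rho(\Gamma_{v})$, we have
\[
[jx,jy]=(\log\gamma_{M})jy=j[x,y].
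\]
So $j$ restricts to a homomorphism of Lie rings
$\rho(\Gamma_{v})\rightarrow\mfl$, and $j\circ\rho$ is a lift over
$\Gamma_{v}$.
\end{proof}

\begin{rem}
The definition of the bracket is a form of the familiar construction of a
$2$-cocycle from an isotropic subalgebra of
$\mfu_{k}\ltimes\mfu_{k}^{*}$.
\end{rem}

\begin{proof}[Proof of Theorem~\ref{thm:unipotent}]
Put $o=o(\rho,\mfu\otimes R)$. The field $K$ has no real places, so
Theorem~\ref{thm:centralisers}\,(1) and Lemma~\ref{lem:local} give
$o\in\Sha^{2}(K,\mfu_{k})$. Let $c\in\Sha^{1}(K,\mfu_{k}^{*})$. It is the
class of an extension $\pi:M\rightarrow\mfu_{k}$ as in
Lemma~\ref{lem:bracket}, and $\pi^{*}c=0$ in $H^{1}(K,M^{*})$. Take
$\mfl$ and $\rho'$ as in that lemma, and lift $\pi|_{\mfl}$ to
$\hat{\pi}:\hat{\mfl}\rightarrow\mfu\otimes R$ by
Theorem~\ref{thm:centralisers}\,(2).

Put $o'=o(\rho',\hat{\mfl})$. The existence of $\hat{\pi}$ shows that
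$(\pi|_{\mfl})_{*}o'=o$. Since $\hat{\mfl}$ has liftable centralisers,
Lemma~\ref{lem:local} shows that $o'\in\Sha^{2}(K,\mfl)$. By
Lemma~\ref{lem:bracket}\,(2), the Galois action on $\mfl$ here is the one
induced from $M$, so $(\pi|_{\mfl})^{*}c=0$. Therefore
\[
\langle o,c\rangle=\langle o',(\pi|_{\mfl})^{*}c\rangle=0.
\]
As $c$ was arbitrary, $o=0$ by (F2).
\end{proof}

\section{\label{sec:Example}A representation of dimension $27$}

We turn to the converse.

\begin{thm}
\label{thm:example}Let $p\geq11$, and let $F$ be a global field such that
$\mu_{p^{2}}\not\subset F(\mu_{p})$. Then there is a representation
$\Gamma_{F}\rightarrow\GL_{27}(\F_{p})$ which does not lift.
\end{thm}

These hypotheses are in force for the rest of the section.

\subsection{An invariant subspace}

Let $\Lambda=\F_{p}[x]$ and $J_{m}=\Lambda/x^{m}$. Consider the modules
\begin{alignat*}{2}
U & =J_{7}\oplus J_{5}\oplus J_{2},\qquad &  & \text{with generators }u_{1},u_{2},u_{3},\\
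P & =J_{7}\oplus J_{6}, &  & \text{with generators }y_{1},y_{2},\\
Q & =J_{5}\oplus J_{2}, &  & \text{with generators }z_{1},z_{2}.
\end{alignat*}
Define $\Lambda$-linear surjections $\pi_{P}:P\rightarrow Q$ and
$\pi_{U}:U\rightarrow Q$ by $\pi_{P}(y_{i})=z_{i}$ and
\[
\pi_{U}(u_{1})=z_{1},\qquad
\pi_{U}(u_{2})=z_{2}-(x+x^{2})z_{1},\qquad
\pi_{U}(u_{3})=x^{3}z_{1}-xz_{2}.
\]
The kernel $S$ of $\pi_{U}$ has dimension $7$ and contains
\[
s_{1}=x^{2}u_{1}+xu_{2}+u_{3},\qquad s_{2}=x^{3}u_{2}+xu_{3}.
\]
We have $x^{5}s_{1}=x^{2}s_{2}=0$. The vectors
\begin{equation}
s_{1},\ xs_{1},\ \dots,\ x^{4}s_{1},\ s_{2},\ xs_{2}
\label{eq:basis}
\end{equation}
are linearly independent, so they form a basis of $S$.

We also need three $\F_{p}$-linear maps, defined on the monomial bases.
\begin{itemize}
\item $\eta:Q\rightarrow S$ sends $xz_{2}$ to $s_{1}$, sends $x^{4}z_{1}$
to $s_{2}$, and kills the other basis vectors.
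\item $D:U\rightarrow U$ sends $x^{j}u_{i}$ to $jx^{j}u_{i}$. Thus
$[D,x]=x$.
\item $b:Q\rightarrow P$ sends each basis vector $x^{j}z_{i}$ to
$x^{j}y_{i}$. Thus $\pi_{P}b=1$, but $b$ is not $\Lambda$-linear.
\end{itemize}

\begin{lem}
\label{lem:linear}With the above notation:
\begin{enumerate}
\item $\Tr(\eta\pi_{X}N|_{S})=0$ for $X\in\{U,P\}$ and all
$N\in\Hom_{\Lambda}(U,X)$;
\item the map $\pi_{U}D|_{S}$ is $\Lambda$-linear, and
$\Tr(\eta\pi_{U}D|_{S})=-1$.
\end{enumerate}
\end{lem}

\begin{proof}
For a basis vector $z$ of $Q$, let $z^{*}$ be the corresponding
coordinate function. For any $\F_{p}$-linear $g:U\rightarrow Q$ we have
\begin{equation}
\Tr(\eta g|_{S})=(xz_{2})^{*}(gs_{1})+(x^{4}z_{1})^{*}(gs_{2}).
\label{eq:trace}
\end{equation}
If $g$ is $\Lambda$-linear, this equals
$\lambda_{2}(gu_{2})+\lambda_{3}(gu_{3})$, where
\[
\lambda_{2}=z_{2}^{*}+(xz_{1})^{*},\qquad
\lambda_{3}=(xz_{2})^{*}+(x^{3}z_{1})^{*}.
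\]
Now $Nu_{2}$ is killed by $x^{5}$ and $Nu_{3}$ by $x^{2}$. So for (1) it
suffices to show that $\lambda_{2}\pi_{X}$ vanishes on the kernel of
$x^{5}$ in $X$, and $\lambda_{3}\pi_{X}$ on the kernel of $x^{2}$.

In $U$, the kernel of $x^{5}$ is generated by $x^{2}u_{1},u_{2},u_{3}$.
In $P$, it is generated by $x^{2}y_{1},xy_{2}$. In both cases its image
in $Q$ lies in the span of
\[
z_{2}-xz_{1},\quad xz_{2},\quad x^{2}z_{1},\quad x^{3}z_{1},\quad x^{4}z_{1},
\]
on which $\lambda_{2}$ vanishes. The kernel of $x^{2}$ in $U$ is
generated by $x^{5}u_{1},x^{3}u_{2},u_{3}$. Its image is spanned by
$x^{3}z_{1}-xz_{2}$ and $x^{4}z_{1}$, on which $\lambda_{3}$ vanishes.
The kernel of $x^{2}$ in $P$ maps to zero. This proves (1).

For $s\in S$ we have $\pi_{U}Dxs=\pi_{U}(xDs+xs)=x\pi_{U}Ds$. Moreover,
\begin{align*}
\pi_{U}Ds_{1} & =\pi_{U}(2x^{2}u_{1}+xu_{2})=(x^{2}-x^{3})z_{1}+xz_{2},\\
\pi_{U}Ds_{2} & =\pi_{U}(3x^{3}u_{2}+xu_{3})=-2x^{4}z_{1},
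\end{align*}
so (2) follows from (\ref{eq:trace}).
\end{proof}

\begin{rem}
The lemma implies that no operator $D'$ with $[D',x]=x$ preserves $S$, so
the pair $(U,S)$ admits no grading. The pair is a variant of Birkhoff's
examples \cite{Birkhoff}. That non-gradable invariant subspaces exist for
nilpotency index $7$ was observed by Ringel and Schmidmeier \cite{RS}.
\end{rem}

Let $C=\langle\sigma\rangle$ be a group of order $p$, and let $\sigma$
act on $U$, $P$, $Q$ and $S$ by $\exp(x)=\sum_{j<7}x^{j}/j!$. A linear
map between these modules is $C$-equivariant exactly when it is
$\Lambda$-linear. For any linear map $g$ between them, $(\sigma-1)^{7}g$
is a linear combination of the maps $x^{i}gx^{j}$ with $i+j\geq7$. These
all vanish when $g=b$ or $g=\eta$. The norm element of $\F_{p}[C]$ is
$(\sigma-1)^{p-1}$, and $p-1\geq7$, so
\begin{equation}
\sum_{i=0}^{p-1}\sigma^{i}b=0,\qquad\sum_{i=0}^{p-1}\sigma^{i}\eta=0.
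\label{eq:norm}
\end{equation}
In particular, $\sigma\mapsto\eta$ defines a cocycle. We denote its class
by
\[
\theta\in H^{1}(C,\Hom(Q,S)).
\]

\begin{lem}
\label{lem:theta}For $X\in\{U,P\}$, the image $\theta_{X}$ of $\theta$ in
$H^{1}(C,\Hom(X,U))$ under $g\mapsto g\pi_{X}$ is zero.
\end{lem}

\begin{proof}
We must show that $\eta\pi_{X}$ lies in $(\sigma-1)\Hom(X,U)$. Under the
trace pairing, this space is the annihilator of
$\Hom(U,X)^{C}=\Hom_{\Lambda}(U,X)$. Now apply
Lemma~\ref{lem:linear}\,(1).
\end{proof}

\subsection{The Galois module}

Let $q_{v}$ denote the order of the residue field at a finite place $v$.
Since $\mu_{p^{2}}\not\subset F(\mu_{p})$, Chebotarev's theorem gives a
place $v_{0}$ of $F$ with
\[
q_{v_{0}}\equiv1\pmod p,\qquad q_{v_{0}}\not\equiv1\pmod{p^{2}}.
\]
The field $F_{v_{0}}$ has a ramified cyclic extension of degree $p$. By
the Grunwald--Wang theorem \cite[9.2.8]{NSW}, a character
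$\Gamma_{F}\rightarrow\Z/p$ can be prescribed at finitely many places.
Hence there is a cyclic extension $L/F$ of degree $p$ which is ramified
at $v_{0}$ and split at all places above $p$. A place which does not
split in $L$ is then finite and prime to $p$, and it is either inert or
totally and tamely ramified.

By weak approximation, choose $a\in L^{\times}$ which is a uniformiser at
the place above $v_{0}$ and a local $p$-th power at the other ramified
places. Write $(a)\in H^{1}(L,\mu_{p})$ for its Kummer class. We identify
$\Gal(L/F)$ with $C$, so that $C$-modules become $\Gamma_{F}$-modules.

Let $B\subset\Hom(Q,P)$ be the $C$-submodule generated by $b$, and put
$B'=(\sigma-1)B$. Composition with $\pi_{P}$ gives an exact sequence
\begin{equation}
0\longrightarrow B'\longrightarrow B\longrightarrow\F_{p}\longrightarrow0,
\label{eq:B}
\end{equation}
in which $\F_{p}$ stands for the scalars in $\End(Q)$. The module $B'$ is
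generated by $(\sigma-1)b$, which is non-zero. Let $\xi$ be a cocycle
representing
\[
\cores_{L/F}\big((\sigma-1)b\otimes(a)\big)\in H^{1}(F,B'(1)).
\]
Define $V$ to be the vector space $U\oplus P(1)$ with the action
\[
\gamma(u,y)=\big(\gamma u,\ \gamma y+\xi(\gamma)\pi_{U}(\gamma u)\big),
\qquad\gamma\in\Gamma_{F}.
\]
Its dimension is $14+13=27$. Since $\pi_{U}(S)=0$, the subspace
$S=S\oplus0$ is a submodule of $V$. Since $\pi_{P}B'=0$, the map
\[
\pi_{V}:V\longrightarrow Q(1),\qquad(u,y)\longmapsto\pi_{P}(y),
\]
is equivariant. It vanishes on $S$.

\begin{lem}
\label{lem:V-local}Let $v$ be a place of $F$ which does not split in $L$.
There are an element $t_{v}\in H^{0}(F_{v},\F_{p}(1))$ and an isomorphism
of $\Gamma_{v}$-modules $V\cong U\oplus P(1)$ which is the identity on
$S$ and under which
\[
\pi_{V}(u,y)=t_{v}\pi_{U}(u)+\pi_{P}(y).
\]
These can be chosen so that $t_{v_{0}}\neq0$, and $t_{v}=0$ for all other
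$v$ ramified in $L$.
\end{lem}

\begin{proof}
Corestriction is invariant under $\sigma$, so the image of $\xi$ in
$H^{1}(F,B(1))$ is $\cores_{L/F}(b\otimes(a'))$, where
$a'=\sigma^{-1}(a)/a$. Let $w$ be the unique place of $L$ above $v$. We
claim that $a'\in a_{0}L_{w}^{\times p}$ for some
$a_{0}\in F_{v}^{\times}$.

If $v$ is ramified, this holds because $a'$ is a unit, the two residue
fields coincide, and principal units are $p$-th powers. If $v$ is inert,
then $a$ is an element of $F_{v}^{\times}$ times a unit of $L_{w}$. The
units modulo $p$-th powers form a group of order at most $p$, on which
$C$ must act trivially. So in this case $a'$ is a $p$-th power.

By the projection formula and (\ref{eq:norm}), the image of $\xi$ in
$H^{1}(F_{v},B(1))$ is therefore
\[
\Big(\sum_{i=0}^{p-1}\sigma^{i}b\Big)\otimes(a_{0})=0.
\]
Choose $b_{v}\in B(1)$ with $\xi(\gamma)=b_{v}-\gamma b_{v}$ for all
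$\gamma\in\Gamma_{v}$. Its image $t_{v}\in\F_{p}(1)$ under (\ref{eq:B})
is invariant, as $\xi$ takes values in $B'(1)$. The map
$(u,y)\mapsto(u,y+b_{v}\pi_{U}(u))$ is an isomorphism of
$\Gamma_{v}$-modules from $U\oplus P(1)$ to $V$, and it has the required
properties.

If $v\neq v_{0}$ is ramified, then $a$ is a $p$-th power in $L_{w}$. Thus
$\xi$ vanishes in $H^{1}(F_{v},B'(1))$, and we can take $b_{v}\in B'(1)$,
which gives $t_{v}=0$. On the other hand, the map $B'\rightarrow\F_{p}$
sending $(\sigma-1)b$ to $1$ takes $\xi$ to the Kummer class of
$N_{L/F}(a)$. This element is a uniformiser at $v_{0}$, so $\xi$ is
non-zero in $H^{1}(F_{v_{0}},B'(1))$. Hence $b_{v_{0}}\notin B'(1)$, that
is, $t_{v_{0}}\neq0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:example}}

Let $\Delta$ be $\Gamma_{F}$ or some $\Gamma_{v}$, and let $X$ be $V$ or
$U$. Suppose that $\hat{X}$ is a lift of the $\Delta$-module $X$ to
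$\Z/p^{2}$. Choose a free $\Z/p^{2}$-direct summand
$\hat{S}\subset\hat{X}$ reducing to $S$. Every other such summand is
$(1+p\ell)\hat{S}$ for some $\ell\in\End(X)$, whose image in
$\Hom(S,X/S)$ is uniquely determined. The equation
$\gamma\hat{S}=(1+p\ell(\gamma))\hat{S}$ thus defines a cocycle, and its
class
\[
\beta(\hat{X})\in H^{1}(\Delta,\Hom(S,X/S))
\]
does not depend on $\hat{S}$. Any other lift of $X$ is obtained by
multiplying the action on $\hat{X}$ by $1+ph$, for a cocycle
$h:\Delta\rightarrow\End(X)$. This adds the image of $h$ to
$\beta(\hat{X})$.

Using the trace pairing $\Hom(Q,S)\times\Hom(S,Q(1))\rightarrow\F_{p}(1)$,
we attach to a lift $\hat{V}$ of $V$ the class
\[
\alpha(\hat{V})=\Tr\big(\theta\cup\pi_{V}\beta(\hat{V})\big)\in H^{2}(\Delta,\mu_{p}).
\]
Its formation commutes with restriction. We will show that for every
place $v$ and every lift $\hat{V}$ over $\Gamma_{v}$,
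\begin{equation}
\alpha(\hat{V})\neq0\quad\Longleftrightarrow\quad v=v_{0}.
\label{eq:claim}
\end{equation}
By (F3), it then follows that there is no lift over $\Gamma_{F}$.

If $v$ splits in $L$, then $\theta$ restricts to zero on $\Gamma_{v}$,
and (\ref{eq:claim}) holds. Assume that $v$ does not split, and identify
$V$ with $U\oplus P(1)$ as in Lemma~\ref{lem:V-local}. Let
$h:\Gamma_{v}\rightarrow\End(V)$ be a cocycle, with components $h_{U}$ in
$\Hom(U,U)$ and $h_{P}$ in $\Hom(U,P(1))$. Modifying $\hat{V}$ by $h$
changes $\alpha(\hat{V})$ by
\[
t_{v}\Tr(\theta_{U}\cup h_{U})+\Tr(\theta_{P}\cup h_{P}),
\]
which is zero by Lemma~\ref{lem:theta}. So we may compute with any one
lift. We will use the direct sum of a lift $\hat{U}$ of $U$ and a lift of
$P(1)$. Identifying $U/S$ with $Q$, we then have
\begin{equation}
\alpha(\hat{V})=t_{v}\Tr\big(\theta\cup\beta(\hat{U})\big).
\label{eq:alpha}
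\end{equation}

If $v$ is inert, then $U$ and $P(1)$ are unramified, and lifts are
obtained by lifting the matrices of Frobenius. We can do this so that
$\hat{S}$ is preserved. Then $\beta(\hat{U})=0$, and so
$\alpha(\hat{V})=0$.

Suppose that $v$ is ramified, and put $q=q_{v}$. Then $q\equiv1\pmod p$,
so $P(1)\cong P$ over $\Gamma_{v}$. The tame quotient of $\Gamma_{v}$ is
the profinite group generated by an inertia generator $\tau$ and a
Frobenius element $\varphi$, subject to
$\varphi\tau\varphi^{-1}=\tau^{q}$ \cite[7.5.3]{NSW}. We may choose them
so that $\tau$ maps to $\sigma$ and $\varphi$ to $1$ in $C$. Lift each
summand $J_{m}$ of $U$ and $P$ to $(\Z/p^{2})[x]/x^{m}$, with
\[
\tau=\exp(x),\qquad\varphi(x^{j})=q^{j}x^{j}.
\]
These are the usual lifts of Steinberg type, and the relation holds
because $\varphi x\varphi^{-1}=qx$. If $v\neq v_{0}$, then $t_{v}=0$, so
$\alpha(\hat{V})=0$ by (\ref{eq:alpha}).

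Finally let $v=v_{0}$, and write $q=1+pr$, where $p\nmid r$. The vectors
(\ref{eq:basis}), read over $\Z/p^{2}$, span a free direct summand
$\hat{S}\subset\hat{U}$ which is stable under $x$, and hence under
$\tau$. On $\hat{U}$ we have $\varphi=1+prD$. Let
$\nu:\Gamma_{v}\rightarrow\F_{p}$ be the unramified character with
$\nu(\varphi)=1$. Since $\pi_{U}D|_{S}$ is invariant by
Lemma~\ref{lem:linear}\,(2), comparing values at $\tau$ and $\varphi$
gives
\[
\beta(\hat{U})=r\nu\otimes\pi_{U}D|_{S}.
\]
Let $\chi:\Gamma_{v}\rightarrow C\cong\F_{p}$ be the character with
$\chi(\tau)=1$. By Lemma~\ref{lem:linear}\,(2) again, pairing with
$\pi_{U}D|_{S}$ takes $\theta$ to $-\chi$. Thus (\ref{eq:alpha}) becomes
\[
\alpha(\hat{V})=-r\,t_{v}(\chi\cup\nu).
\]
Here $r$ and $t_{v}$ are non-zero. The character $\chi$ is ramified and
$\nu$ is unramified and non-trivial, so $\chi\cup\nu\neq0$ by the formula
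for the tame symbol. This proves (\ref{eq:claim}), and with it
Theorem~\ref{thm:example}.\qed

\section{\label{sec:Main}The main theorem}

We now combine the results of the last two sections.

\begin{thm}
\label{thm:Main}For every $n\geq1$ there is a number $p_{0}(n)$ such that
the following hold for all global fields $F$ and all finite fields $k$ of
characteristic $p\neq\chara F$.
\begin{enumerate}
\item Suppose that $\mu_{p^{2}}\subset F(\mu_{p})$ and $p>p_{0}(n)$. Let
$G$ be $\GL_{n}$, $\SL_{n}$, or the upper triangular subgroup of
$\GL_{n}$. Then every homomorphism $\Gamma_{F}\rightarrow G(k)$ lifts to
$G(W_{2}(k))$.
\item Suppose that $\mu_{p^{2}}\not\subset F(\mu_{p})$, $p\geq11$ and
$n\geq27$. Then some homomorphism $\Gamma_{F}\rightarrow\GL_{n}(k)$ does
not lift to $\GL_{n}(W_{2}(k))$.
\end{enumerate}
\end{thm}

\begin{proof}
Choose $p_{0}(n)>n$ such that Theorem~\ref{thm:unipotent} applies to
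$\mfu=\mfn_{n}$ whenever $p>p_{0}(n)$. Let
$\rho:\Gamma_{F}\rightarrow G(k)$ be as in (1). Let $K$ be the extension
of $F(\mu_{p})$ corresponding to a Sylow $p$-subgroup of
$\rho(\Gamma_{F(\mu_{p})})$. Then $[K:F]$ is prime to $p$ and
$\mu_{p^{2}}\subset K$. The unitriangular group is a Sylow $p$-subgroup
of $G(k)$, so after conjugating $\rho$ we may assume that it contains
$\rho(\Gamma_{K})$. By Theorem~\ref{thm:unipotent}, $\rho|_{\Gamma_{K}}$
has a unitriangular lift. The obstruction class of $\rho$ therefore
vanishes over $K$, and hence over $F$.

For (2), take $(V\otimes k)\oplus k^{n-27}$, with $V$ as in
Section~\ref{sec:Example}.
\end{proof}

\begin{rem}
For $F=\Q$ the choices in Section~\ref{sec:Example} can be made
explicitly. Take a prime $\ell$ such that $p$ divides $\ell-1$ exactly
once and $p$ is a $p$-th power modulo $\ell$. Such primes exist by
Chebotarev's theorem, as $\mu_{p^{2}}\not\subset\Q(\mu_{p},p^{1/p})$. Let
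$L$ be the subfield of $\Q(\zeta_{\ell})$ of degree $p$, and let $a$ be
the norm of $1-\zeta_{\ell}$ to $L$. Then $V$ is unramified at all primes
other than $p$ and $\ell$, and its only composition factors are $\F_{p}$
and $\mu_{p}$.
\end{rem}

\section{\label{sec:Semisimple}The semisimple case}

The representation $V$ is not semisimple, and this cannot be avoided. The
following statement is a short consequence of two known theorems, and it
may be known to experts. We keep the assumption that $p$ is odd, the case
$p=2$ being covered by \cite{Scavia}.

\begin{prop}
Let $F$ be a global field. Every semisimple representation
$\rho:\Gamma_{F}\rightarrow\GL_{n}(k)$ lifts.
\end{prop}

\begin{proof}
By Clifford's theorem, $\rho$ remains semisimple over $F(\mu_{p})$. By
the reductions in Section~\ref{sec:Notation}, we may therefore assume
that $\mu_{p}\subset F$ and that $\rho$ is absolutely irreducible. Every
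representation of a local field lifts \cite{Boeckle}, so the obstruction
class of $\rho$ lies in $\Sha^{2}(F,\M_{n}(k))$. The module $\M_{n}(k)$
is self-dual, so by (F2) it suffices to prove that
$\Sha^{1}(F,\M_{n}(k))=0$.

Let $c$ be a cocycle representing a class in this group. Then
$\rho_{c}=(1+tc)\rho$ is a representation over $k[t]/t^{2}$ which is
conjugate to $\rho$ on every decomposition group. By Chebotarev's
theorem, $\Tr\rho_{c}=\Tr\rho$. Two representations over a local ring
with equal traces and absolutely irreducible reduction are conjugate
\cite[Th\'eor\`eme~1]{Carayol}. By Schur's lemma, the matrix conjugating
$\rho$ to $\rho_{c}$ can be scaled to have the form $1+tA$. Then
$c(\gamma)=A-\rho(\gamma)A\rho(\gamma)^{-1}$, so $c$ is a coboundary.
\end{proof}

\end{document}
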